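\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\NE}{\overline{\rm NE}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title[Irrational Waldschmidt constants of Ehrhart rings]{Irrational Waldschmidt constants of Ehrhart rings of lattice quadrilaterals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

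\begin{abstract}
We give lattice quadrilaterals such that, over every field, the prime ideal of the point $(1,1)$ in the Ehrhart ring has an irrational Waldschmidt constant.
Its symbolic Rees ring is not Noetherian, and even the Hilbert series of this ring is not a rational function.
The corresponding blow-up of a toric surface has Picard number three, and its cone of curves has irrational extremal rays in every characteristic.
For a hexagon we obtain uncountably many extremal rays.

It follows that the $q$-Ehrhart series of a lattice polygon need not be rational, contrary to a conjecture of Reiner and Rhoades.
\end{abstract}

\section{Introduction}

Let $k$ be a field and $P\subset\bR^2$ a rational convex polygon. Put $A=k[v^{\pm1},w^{\pm1}]$ and $\fm=(v-1,w-1)A$, and consider the Ehrhart ring
\[
E(P,\lambda)=\bigoplus_{d\ge0}\Bigl(\bigoplus_{(\alpha,\beta)\in dP\cap\bZ^2}kv^\alpha w^\beta\Bigr)\lambda^d\subset A[\lambda]
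\]
with its prime ideal $\fp_P=E(P,\lambda)\cap\fm A[\lambda]$.
The symbolic Rees ring $R_s(\fp_P)=\bigoplus_{r\ge0}\fp_P^{(r)}t^r$ is a ring of sections on the blow-up $Y_P$ of the toric surface $\operatorname{Proj}E(P,\lambda)$ at the point $(1,1)$. Its most basic asymptotic invariant is the Waldschmidt constant
\[
\widehat\alpha(\fp_P)=\lim_{r\to\infty}\frac1r\min\{d\mid[\fp_P^{(r)}]_d\ne0\},
\]
which is rational whenever $R_s(\fp_P)$ is Noetherian.

For a suitable triangle, $\fp_P$ is the space monomial prime $\fp_{a,b,c}$. Its symbolic powers have been studied for forty years in connection with Cowsik's question~\cite{Cow}. Non-Noetherian examples in characteristic $0$ are due to Goto--Nishida--Watanabe~\cite{GNW}, Gonz\'alez--Karu~\cite{GK} and others. Kurano~\cite{K1} stresses two open problems.

The first is whether a negative curve always exists. When $\sqrt{abc}\notin\bZ$, this asks whether $\widehat\alpha(\fp_{a,b,c})$ is rational (cf.~\cite{CK}). The second is whether $R_s(\fp_{a,b,c})$ is always Noetherian in positive characteristic. By Cutkosky~\cite{C91}, it is Noetherian there if a negative curve exists.

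Several counterexamples to finite generation are known for other polygons. Gonz\'alez Anaya--Gonz\'alez--Karu~\cite{GGK2} found triangles for which, in characteristic $0$, a boundary ray of the cone of curves contains no curve. Kurano~\cite{K2} found a triangle whose ring is Noetherian only in characteristic $2$ and $3$. Castravet--Laface--Tevelev--Ugaglia~\cite{CLTU} constructed surfaces $Y_P$ with non-polyhedral cones in every characteristic, using curves of genus one and self-intersection zero. In all these works the ray responsible for the failure is rational.
Irrational rays now follow from the work on Nagata's conjecture~\cite{OAI} and on Seshadri constants~\cite{LU}. However, those results concern very general points in families with moduli, while $Y_P$ is defined over the prime field.

In this paper we show that both problems have a negative answer once triangles are replaced by quadrilaterals. One example works over all fields. To our knowledge, these are the first irrational values of $\widehat\alpha(\fp_P)$. The problems for triangles are not settled here (see Remark~\ref{triangles}).

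Following~\cite{K1}, an irreducible $\varphi\in\fm^r$ is called an \emph{$r$-nct} if its Newton polygon $P_\varphi$ has area $|P_\varphi|<r^2/2$. Our main result is as follows.

\begin{Theorem}\label{main}
Let $k$ be any field and $n\ge2$ an even integer. Let $P_n$ be the quadrilateral with vertices
\[
(0,0),\quad(4n-2,\,3-6n),\quad(4n+4,\,0),\quad(2,\,2n+1).
\]
\begin{enumerate}
\item The Waldschmidt constant of $\fp_{P_n}$ is irrational. More precisely,
\[
\widehat\alpha(\fp_{P_n})^{-1}=2n(n+2)-2(n-1)\sqrt{n^2-2}.
\]
\item The series $\sum_{r,d\ge0}\dim_k[\fp_{P_n}^{(r)}]_d\,q^rs^d$ is not a rational function. In particular, $R_s(\fp_{P_n})$ is not Noetherian.
\end{enumerate}
Assume further that $k$ is algebraically closed.
\begin{enumerate}
\setcounter{enumi}{2}
\item The surface $Y_{P_n}$ has Picard number three. Its closed cone of curves $\NE(Y_{P_n})$ has two extremal rays that contain no non-zero rational class.
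\item For infinitely many $r$ there is an $r$-nct $\varphi$ such that $P_\varphi$ has the same normal fan as $P_n$, and $\varphi$ defines a $(-1)$-curve in the smooth locus of $Y_{P_n}$. In particular, $\NE(Y_{P_n})$ is not polyhedral.
\item For the hexagon $P=P_2+P_4$, the cone $\NE(Y_P)$ has uncountably many extremal rays.
\end{enumerate}
\end{Theorem}

For example, $P_2$ has vertices $(0,0)$, $(6,-9)$, $(12,0)$, $(2,5)$, and
\[
\widehat\alpha(\fp_{P_2})=\frac{1}{16-2\sqrt2}
\]
over $\bQ$ as well as over $\mathbb F_2$. Three is the least Picard number for which a cone of curves can fail to be polyhedral.

The theorem has a consequence in combinatorics. For a lattice polytope $P$, let $i_P(d;q)$ be the Hilbert series of the associated graded ring, with respect to degree, of the ring of real polynomial functions on the finite set of lattice points of $dP$. Reiner and Rhoades~\cite{RR} conjectured that the $q$-Ehrhart series $\sum_di_P(d;q)s^d$ is always a rational function. Cavey~\cite{Ca} related this series to the blow-up $Y_P$ and disproved their further conjecture that the underlying algebra is finitely generated.

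\begin{Corollary}\label{qEhr}The $q$-Ehrhart series of $P_n$ is not a rational function.
\end{Corollary}

All edges of $P_n$ have slopes in $\frac12+\bZ$. This makes the anticanonical class of a resolution of $Y_{P_n}$ a non-negative combination of curves that span a negative definite space of codimension two. The orthogonal plane has irrational isotropic lines. Adjunction leaves only a few types of curve that could be negative on these lines, and a parity argument excludes each of them.

The idea of obtaining irrational boundaries from an indefinite binary form on a surface of Calabi--Yau type is old; see \cite{C86} and \cite{CS}, and \cite{To} and \cite{GHK} for rational surfaces. Half-integer slopes already occur in families of negative curves in \cite{K1} and \cite{GGK1}.

We fix notation in section~\ref{prelim}, prove the nefness statement in section~\ref{half}, and deduce Theorem~\ref{main} and Corollary~\ref{qEhr} in section~\ref{proofs}.

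\section{Preliminaries}\label{prelim}

From now on $P$ is a lattice polygon. Inverting a monomial in the interior of $E(P,\lambda)$ gives $A[\lambda^{\pm1}]$. Hence
\begin{equation}\label{symb}
[\fp_P^{(r)}]_d=\{\varphi\in\fm^r\mid P_\varphi\subset dP\}\,\lambda^d .
\end{equation}
This space is cut out by linear equations with integer coefficients, so its dimension does not change under field extension. We therefore assume that $k$ is algebraically closed, except in the proof of Corollary~\ref{qEhr}.

\begin{Definition}
We put
\[
\mu_P(d)=\max\{r\mid[\fp_P^{(r)}]_d\ne0\},\qquad\tau(P)=\lim_{d\to\infty}\frac{\mu_P(d)}d .
\]
\end{Definition}

The function $\mu_P$ is non-decreasing and superadditive. Thus $\tau(P)=\sup_d\mu_P(d)/d$ and $\widehat\alpha(\fp_P)=1/\tau(P)$.

\begin{Remark}\label{toric}
We recall some toric geometry from~\cite{CLS}. Let $\Sigma$ be a smooth complete fan in $\bR^2$, and let $Y_\Sigma$ be the blow-up of the toric surface $X_\Sigma$ at $(1,1)$, with exceptional curve $E$. Each primitive ray generator $\nu$ gives a boundary curve $D_\nu$, and
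\[
-K=\sum_\nu D_\nu-E .
\]
If $\nu'$ and $\nu''$ are the neighbours of $\nu$, then $\nu'+\nu''=-(D_\nu^2)\,\nu$.

Let $Q$ be a real convex polygon, possibly a segment, whose normal fan is refined by $\Sigma$. It defines a nef class $H_Q$ on $Y_\Sigma$, which is additive in $Q$. We have $H_Q^2=2|Q|$ and $H_Q.E=0$. The number $H_Q.D_\nu$ is the lattice length of the edge of $Q$ with inner normal $\nu$. If $\Sigma$ refines the normal fan of $P$, then \eqref{symb} gives
\[
[\fp_P^{(r)}]_d=H^0(Y_\Sigma,\mathcal O(dH_P-rE)).
\]

Every curve on $Y_\Sigma$ other than $E$ and the $D_\nu$ is the proper transform $C_\varphi$ of the curve defined by an irreducible $\varphi\in A$. (By a curve we mean a prime divisor.) Its class is $H_Q-rE$. Here $r$ is the multiplicity of $\varphi$ at $(1,1)$, and $Q$ is the lattice polygon circumscribed about $P_\varphi$ by lines normal to the rays of $\Sigma$. We call $Q$ the \emph{polygon of $C_\varphi$}. If $C_\varphi$ contains no torus-fixed point, then $Q=P_\varphi$.
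\end{Remark}

On a smooth projective surface $Y$, the \emph{positive cone} is the closed cone of classes that have non-negative square and non-negative degree on an ample class. Any two of its members have non-negative product. The cone $\NE(Y)$ is the closed cone generated by the positive cone and the curves of negative self-intersection. Every extremal ray of negative square is spanned by such a curve \cite[II.4.12]{Ko}.

\begin{Lemma}\label{extremal}
Let $N$ be a nef real class on $Y$ with $N^2=0$. If the ray $\bR_{\ge0}N$ contains no non-zero rational class, then it is extremal in $\NE(Y)$.
\end{Lemma}

\begin{proof}
We may assume $N\ne0$. Suppose $N=M_1+M_2$ with $M_i\in\NE(Y)$. Then $N.M_i=0$. By Zariski decomposition and the Hodge index theorem, $M_i=a_iN+Z_i$, where $Z_i$ is an effective real divisor whose components are orthogonal to $N$.

If $Z_1+Z_2\ne0$, then $N$ is proportional to $Z_1+Z_2$. The classes of the components of $Z_1+Z_2$ then span a rational subspace of $N^\perp$ that contains $N$. The radical of the intersection form on this subspace is $\bR N$, so $\bR N$ is rational. This is a contradiction, and hence $Z_1=Z_2=0$.
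\end{proof}

\begin{Lemma}\label{series}
Let $c_d\in\bR[q]$ be non-zero polynomials such that $\deg(c_d)/d$ tends to an irrational number $\tau$. Then $F=\sum_dc_ds^d$ is not in $\bR(q,s)$.
\end{Lemma}

\begin{proof}
Extend the absolute value $|c|=2^{\deg c}$ to a completed algebraic closure of $\bR((q^{-1}))$. All non-zero values lie in $2^{\bQ}$, and $F$ has radius of convergence $2^{-\tau}$.

Suppose $F=f/g$ with $f,g\in\bR(q)[s]$ coprime. Then $g(0)\ne0$ and $g$ is not constant. Let $\rho\in2^\bQ$ be the least absolute value of a root of $g$. Expanding $1/g$ in geometric series shows that the radius of convergence is at least $\rho$. If it were larger, we could evaluate $gF=f$ at a root of $g$ and obtain a common root of $f$ and $g$. Thus $2^{-\tau}=\rho$, a contradiction.
\end{proof}

\section{Polygons with half-integer slopes}\label{half}

We call the elements of $\frac12+\bZ$ half-integers. A lower edge of slope $s$ has inner normal $(-s,1)$, and an upper edge of slope $s$ has inner normal $(s,-1)$. We denote the corresponding boundary curves by $L_s$ and $U_s$. The curves for the rays $(1,0)$ and $(-1,0)$ are denoted by $G_1$ and $G_2$.

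\begin{Definition}
A fan is \emph{admissible} if its boundary curves are $G_1$, $G_2$, the $L_s$ for $s\in S^-$, and the $U_s$ for $s\in S^+$. Here each of $S^-$ and $S^+$ is required to consist of all the integers in an interval with integer end points, together with some of the half-integers in that interval.
\end{Definition}

An admissible fan is smooth and complete, and its boundary curves of half-integer slope are $(-1)$-curves. Put $V=C_{w-1}$. Its polygon is the vertical unit segment. Therefore $V^2=-1$ and $V.G_1=V.G_2=1$, and $V$ meets no other boundary curve. If $Q$ has horizontal width $m$, then $V.(H_Q-rE)=m-r$.

\begin{Lemma}\label{adjunction}
Let $\Sigma$ be admissible, and let $C=C_\varphi\ne V$ be a curve on $Y_\Sigma$ with $C^2<0$. Then $C$ is a $(-1)$-curve, and one of the following holds.
\begin{enumerate}
\item[(a)] $C.V=1$.
\item[(b)] $C$ is disjoint from $V$, $G_1$ and $G_2$, and its total intersection number with the boundary curves of integer slope is $2$.
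\end{enumerate}
If in case {\rm(b)} the curve $C$ meets $L_s$ and $U_{s'}$ with $s,s'\in\bZ$, then $s\equiv s'\pmod2$.
\end{Lemma}

\begin{proof}
Let $Q$ be the polygon of $C$, let $m$ be its horizontal width, and put $r=C.E$. Let $I$, $M$ and $J$ be the total lattice lengths of the edges of $Q$ of integer slope, of half-integer slope, and vertical, respectively. A primitive vector of half-integer slope has the form $(2,\text{odd})$, so $2m=I+2M$. Hence
\begin{equation}\label{antican}
-K.C=I+M+J-r=C.V+\tfrac12I+J\ge0 .
\end{equation}
By adjunction, $(C^2,K.C)$ is $(-2,0)$ or $(-1,-1)$.

In the first case $I=J=0$ and $r=m$. All edges of $Q$ then have even horizontal extent, and their slopes differ by integers. For a convex chain of edges with extents $\ell_i$ and slopes $s_i$, twice the area between the chain and its chord is
\begin{equation}\label{area}
\sum_{i<j}\ell_i\ell_j\,|s_i-s_j| .
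\end{equation}
So both $2|Q|$ and $r^2$ are divisible by $4$. This contradicts $2|Q|-r^2=-2$, and $C$ is a $(-1)$-curve.

By \eqref{antican}, the triple $(C.V,I,J)$ is $(1,0,0)$, $(0,2,0)$ or $(0,0,1)$. In the last case, the lower and the upper boundary of $Q$ each consist of $m/2$ steps $(2,\text{odd})$. Their total rises then have the same parity. But they differ by $\pm1$, since $J=1$, so this case does not occur.

Finally, suppose that in case (b) the curve $C$ meets $L_s$ and $U_{s'}$ with $s,s'\in\bZ$. The two boundaries each consist of $(m-1)/2$ steps $(2,\text{odd})$, together with one step $(1,s)$ and $(1,s')$ respectively. Their total rises are equal, so $s\equiv s'\pmod2$.
\end{proof}

Fix an even integer $n\ge2$. Let $\Sigma_n$ be the admissible fan with
\[
S^-=\{-2,-1,\dots,n\}\cup\{-\tfrac32,\,n-\tfrac12\},\qquad
S^+=\{-1,0,\dots,n+1\}\cup\{-\tfrac12,\,n+\tfrac12\}.
\]
The four half-integers are the slopes of the edges of $P_n$. We write $D_1,\dots,D_4$ for the corresponding curves. The boundary cycle and its self-intersection numbers are as follows, where the second row continues the first:
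\[
\begin{array}{ccccccccc}
G_1&L_{-2}&D_1&L_{-1}&L_0&\cdots&L_{n-2}&L_{n-1}&D_2\\
-(n+3)&-2&-1&-3&-2&\cdots&-2&-3&-1
\end{array}
\]
\[
\begin{array}{ccccccccccc}
L_n&G_2&U_{-1}&D_3&U_0&U_1&\cdots&U_{n-1}&U_n&D_4&U_{n+1}\\
-2&-(n+1)&-2&-1&-3&-2&\cdots&-2&-3&-1&-2
\end{array}
\]

Let $\Gamma$ be the set consisting of $V$, $G_1$, $G_2$ and the boundary curves of integer slope. Their union has three connected components.
\begin{itemize}
\item The \emph{lower chain} $L_{-1},\dots,L_{n-1}$. Its two ends have odd slope.
\item The \emph{upper chain} $U_0,\dots,U_n$. Its two ends have even slope.
\item A \emph{tree} formed by the chain $G_1,V,G_2$ and four \emph{legs}. The legs $L_{-2},U_{n+1}$ meet $G_1$, and the legs $L_n,U_{-1}$ meet $G_2$.
\end{itemize}

For $0\le t\le n$, let $Q(t)$ be the polygon with vertices
\[
(0,0),\qquad\frac{n-t}{n+1}\Bigl(1,-\frac32\Bigr),\qquad\Bigl(1,\,t-\frac12\Bigr),\qquad\frac t{n+1}\Bigl(1,\,n+\frac12\Bigr).
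\]
Its width is $1$. Its edges correspond to $D_1,\dots,D_4$ and have horizontal extents
\[
\frac{n-t}{n+1},\qquad\frac{1+t}{n+1},\qquad\frac{n+1-t}{n+1},\qquad\frac t{n+1}.
\]
We have $P_n=4(n+1)\,Q(\frac12)$.

Put $N(t)=H_{Q(t)}-E$. This class is an affine function of $t$, and
\[
N(t).E=1,\qquad N(t).K=0,\qquad N(t).R=0\quad(R\in\Gamma).
\]
By \eqref{area}, $N(t)^2=(2nt-2t^2-1)/(n+1)$. Polarizing, we obtain
\begin{equation}\label{form}
N(t).N(t')=\frac{n^2-2-(2t-n)(2t'-n)}{2(n+1)} .
\end{equation}
Put
\[
t_\pm=\frac{n\pm\sqrt{n^2-2}}2\in(0,n),\qquad N_\pm=N(t_\pm).
\]
Then $N_\pm^2=0$ and $N_+.N_->0$. Both classes lie in the positive cone, since they have positive degree on $H_{P_n}$.

The integer $n^2-2$ is not a square, so $N_+$ and $N_-$ are Galois conjugate. They span a plane $\Lambda$, defined over $\bQ$, that has no non-zero rational isotropic vector. A rational class orthogonal to one of $N_\pm$ is orthogonal to $\Lambda$.

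The space $\Lambda^\perp$ is negative definite by the Hodge index theorem. The surface $Y_{\Sigma_n}$ has Picard number $2n+11$, and $\Gamma$ has $2n+9$ elements. These are linearly independent. Indeed, only $V$ involves $E$, and a relation among boundary curves is given by a linear form on the rays, which is zero if it vanishes on the rays of $D_1$ and $D_2$. Hence $\Gamma$ is a basis of $\Lambda^\perp$.

\begin{Proposition}\label{nef}
The classes $N_+$ and $N_-$ are nef on $Y_{\Sigma_n}$, in every characteristic.
\end{Proposition}

\begin{proof}
These classes are positive on $E$ and on the $D_i$, and zero on $\Gamma$. Let $C$ be any other curve. It suffices to find an effective $\bQ$-divisor $Z$, supported on $\Gamma$, with $(C+Z)^2\ge0$. For then $C+Z$ lies in the positive cone, and $C.N_\pm=(C+Z).N_\pm\ge0$.

If $C^2\ge0$, take $Z=0$. Otherwise Lemma~\ref{adjunction} applies and $C^2=-1$. In case (a), take $Z=V$. In case (b), there are curves $R,R'\in\Gamma$ of integer slope, possibly equal, such that $C.Z$ is the sum of the coefficients of $R$ and $R'$ in $Z$, for every $Z$ supported on $\Gamma$.

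First assume that $R$ and $R'$ lie in the same connected component. If this component is a chain, let $Z$ be half the sum of its curves. If it is the tree, then $R$ and $R'$ are legs, and we let $Z=\frac12(R+R')$. In both cases $(C+Z)^2\ge0$. Indeed, $C.Z=1$ and $Z^2=-1$, except when $R=R'$ is a leg, in which case $(C+Z)^2=1$.

Next assume that $R$ and $R'$ lie in different components. To each curve $R$ of integer slope we attach an effective divisor $Z_R$ supported on the component of $R$, and we put
\[
\gamma(R)=2\,(\text{coefficient of $R$ in $Z_R$})+Z_R^2,\qquad\delta=\frac1{4(n+1)} .
\]

(i) Suppose that $R=R_0$ is an end of a chain $R_0,R_1,\dots,R_n$. Put
\[
Z_R=\delta\sum_{j=0}^n\bigl(2(n-j)+1\bigr)R_j .
\]
Then $Z_R.R_0=-1$, and $Z_R.R_j=0$ for $j>0$. Hence $\gamma(R)=(2n+1)\delta=\frac12-\delta$.

(ii) Suppose that $R$ is an inner curve of a chain, and let $R_1$ be a neighbour of $R$. Put $Z_R=\frac15(3R+R_1)$. Since $R^2=-2$ and $R_1^2\ge-3$, we get $\gamma(R)\ge\frac35>\frac12+\delta$.

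(iii) Suppose that $R$ is a leg meeting $G_i$, and let $R_1$ be the other leg meeting $G_i$. Put
\[
\widehat G=G_i+\tfrac12R+\tfrac12R_1+V,\qquad Z_R=\tfrac12R+2\delta\,\widehat G .
\]
The divisor $\widehat G$ is orthogonal to $R$, $R_1$ and $V$, and $\widehat G^2=G_i^2+2\ge-(n+1)$. Hence
\[
\gamma(R)\ge(1+2\delta)-\tfrac12-\delta=\tfrac12+\delta .
\]

Now
\[
(C+Z_R+Z_{R'})^2=-1+\gamma(R)+\gamma(R') .
\]
This is non-negative unless one of $R$, $R'$ is an end of the lower chain and the other is an end of the upper chain. In that case their slopes have opposite parity, which is excluded by Lemma~\ref{adjunction}.
\end{proof}

\section{The Waldschmidt constant and the cone of curves}\label{proofs}

We keep the notation of section~\ref{half}. The first proposition computes $\tau$ for a whole interval of quadrilaterals.

\begin{Proposition}\label{tau}
Let $P=bQ(t)$ be a lattice polygon, where $b>0$ and $t_-<t<t_+$. Then
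\[
\tau(P)=b\left(1+\frac{n^2-2-|2t-n|\sqrt{n^2-2}}{2(n+1)}\right).
\]
This number is irrational unless $t=n/2$.
\end{Proposition}

\begin{proof}
Write $H=H_P=b\,(N(t)+E)$. Label the two classes $N_\pm$ as $N$ and $N'$ so that $H.N\le H.N'$, and put $\tau=H.N$. By \eqref{form}, $\tau$ is the number in the statement, and $\tau>b$.

If $dH-rE$ is effective, then $d\tau-r=(dH-rE).N\ge0$ by Proposition~\ref{nef}. Thus $\tau(P)\le\tau$.

Conversely, put $D=H-\tau E$. Since $D.N=0$, we can write $D=cN+Z$ with $Z$ in the span of $\Gamma$. Pairing with $N'$ gives $c\ge0$. We have $Z.V=b-\tau<0$, and $Z.R=0$ for all other $R\in\Gamma$. As $\Gamma$ is negative definite, it follows that $Z$ is effective. So $D$ is pseudo-effective.

For rational $\theta$ with $0<\theta<\tau$, the class
\[
H-\theta E=\Bigl(1-\frac\theta\tau\Bigr)H+\frac\theta\tau D
\]
is therefore big. Hence $\tau(P)\ge\theta$, and so $\tau(P)=\tau$. The last assertion holds because $b$ and $t$ are rational.
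\end{proof}

Let $\Sigma$ be an admissible fan that refines $\Sigma_n$. We use the same symbols for the pull-backs of $N_\pm$ and $\Lambda$ to $Y_\Sigma$. The classes $N_\pm$ remain nef. The space $\Lambda^\perp$ contains $K$, $V$ and all boundary curves except $D_1,\dots,D_4$.

\begin{Proposition}\label{isometry}
There are an isometry $g$ of $\Pic(Y_\Sigma)$ and a real number $\eta>1$ such that $gN_\pm=\eta^{\pm1}N_\pm$, the map $g$ is the identity on $\Lambda^\perp$, and
\[
g(\NE(Y_\Sigma))=\NE(Y_\Sigma).
\]
\end{Proposition}

\begin{proof}
The lattice $\Lambda_\bZ=\Lambda\cap\Pic(Y_\Sigma)$ is indefinite of rank two and has no non-zero isotropic vector. By Pell's equation, it has an isometry $g$ with $gN_\pm=\eta^{\pm1}N_\pm$ for some $\eta>1$. Replacing $g$ by a power, we may assume that it acts trivially on the finite group $\Lambda_\bZ^*/\Lambda_\bZ$. Extended by the identity on $\Lambda^\perp$, it then preserves $\Pic(Y_\Sigma)$. It fixes $K$ and preserves the positive cone. Hence it preserves the set
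\[
\mathcal S=\{c\in\Pic(Y_\Sigma)\mid c^2=K.c=-1,\ c.N_->0\}.
\]

Every $c\in\mathcal S$ is effective by Riemann--Roch. Indeed, $\chi(c)=1$, and $h^0(K-c)=0$ because $(K-c).N_-<0$.

Conversely, let $C$ be a curve with $C^2<0$ that does not lie in $\Lambda^\perp$. Then $C.N_->0$. Moreover, $C$ is a $(-1)$-curve: it is $E$, one of the $D_i$, or a curve covered by Lemma~\ref{adjunction}. So $C\in\mathcal S$.

Thus $\NE(Y_\Sigma)$ is the closed cone generated by the positive cone, by $\mathcal S$, and by the curves in $\Lambda^\perp$. Each of these three sets is stable under $g^{\pm1}$.
\end{proof}

For every real class $x$ we have
\begin{equation}\label{limit}
\lim_{j\to\infty}\eta^{-j}g^{\pm j}x=\frac{x.N_\mp}{N_+.N_-}\,N_\pm .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
(1) Apply Proposition~\ref{tau} with $b=4(n+1)$ and $t=\frac12$. This is allowed, because $t_+>1$ and $t_-=1/(2t_+)<\frac12$. We obtain
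\begin{align*}
\tau(P_n)&=4(n+1)+2(n^2-2)-2(n-1)\sqrt{n^2-2}\\
&=2n(n+2)-2(n-1)\sqrt{n^2-2}.
\end{align*}

(2) The coefficient of $s^d$ is a polynomial in $q$ of degree $\mu_{P_n}(d)$. So the series is not rational, by (1) and Lemma~\ref{series}. A Noetherian bigraded algebra whose part of degree $(0,0)$ is $k$ has a rational Hilbert series, so $R_s(\fp_{P_n})$ is not Noetherian.

(3) The normal fan of $P_n$ has four rays, so $Y_{P_n}$ has Picard number three. The morphism $Y_{\Sigma_n}\to Y_{P_n}$ contracts exactly the curves in $\Gamma\setminus\{V\}$. Pull-back identifies $\NE(Y_{P_n})$ with the part of $\NE(Y_{\Sigma_n})$ orthogonal to these curves. This part contains $N_\pm$, which span extremal rays by Proposition~\ref{nef} and Lemma~\ref{extremal}.

(4) Take $\Sigma=\Sigma_n$ in Proposition~\ref{isometry}. Since $E$ spans an extremal ray, so does $g^jE$. This ray is therefore spanned by a curve $C_j$ of negative self-intersection. As $C_j\notin\Lambda^\perp$, we have $C_j^2=-1$, and so the class of $C_j$ is $g^jE$.

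By \eqref{limit}, the numbers $r_j=C_j.E$ and $C_j.D_i$ tend to infinity. So for large $j$ we have $C_j=C_\varphi$ with $\varphi$ irreducible of multiplicity $r_j$.

For $R\in\Gamma\setminus\{V\}$ we have $C_j.R=E.R=0$. Hence $C_j$ maps isomorphically into the smooth locus of $Y_{P_n}$. It also contains no torus-fixed point, because each such point lies on a curve of $\Gamma\setminus\{V\}$. Thus $P_\varphi$ is the polygon of $C_j$. Its edges correspond exactly to $D_1,\dots,D_4$, and $2|P_\varphi|=r_j^2-1$. So $\varphi$ is an $r_j$-nct. The curves $C_j$ span infinitely many extremal rays of $\NE(Y_{P_n})$.

(5) Let $\Sigma$ be the fan whose rays are those of $\Sigma_2$ and $\Sigma_4$; it is admissible. Let $\Lambda$, $g$ and $\Lambda'$, $g'$ be the planes and isometries on $Y_\Sigma$ obtained for $n=2$ and $n=4$. The space $\Lambda+\Lambda'$ is stable under $g$ and $g'$. It consists of classes pulled back from $Y_P$, where $P=P_2+P_4$.

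The planes $\Lambda$ and $\Lambda'$ contain two nef isotropic rays each. These four rays are distinct, because the first two are defined over $\bQ(\sqrt2)$, the other two over $\bQ(\sqrt{14})$, and none over $\bQ$. Let $\Omega$ be the union of their orbits under the group generated by $g$ and $g'$. This group preserves the nef cone, so the closure $\overline\Omega$ consists of nef isotropic rays in $\Lambda+\Lambda'$.

By \eqref{limit}, each of the two rays in $\Lambda$ is a limit of other rays of $\Omega$: apply powers of $g^{\pm1}$ to a nef isotropic ray in $\Lambda'$. The same argument applies to the two rays in $\Lambda'$. Hence $\Omega$ has no isolated point. Thus $\overline\Omega$ is a non-empty perfect compact set, and it is uncountable. All but countably many of its rays contain no non-zero rational class. These rays are extremal in $\NE(Y_\Sigma)$ by Lemma~\ref{extremal}, and hence in $\NE(Y_P)$.
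\end{proof}

\begin{proof}[Proof of Corollary~\ref{qEhr}]
We use the duality underlying~\cite{Ca}. Take $k=\bR$ and $P=P_n$. A Laurent polynomial $\sum_uc_uv^{u_1}w^{u_2}$ lies in $\fm^r$ if and only if $\sum_uc_uf(u)=0$ for all polynomials $f$ of degree less than $r$. By \eqref{symb}, these polynomials give all functions on $dP\cap\bZ^2$ if and only if $r>\mu_P(d)$. Therefore $\deg_qi_P(d;q)=\mu_P(d)$. The claim follows from Theorem~\ref{main}~(1) and Lemma~\ref{series}.
\end{proof}

\begin{Remark}
Let $\varphi$ be an $r$-nct as in the proof of Theorem~\ref{main}~(4). Since $-K.C_\varphi=1$, the polygon $P_\varphi$ has $r+1$ boundary lattice points, and $C_\varphi\simeq\bP^1$. So conditions (7)--(11) of \cite[Theorem~1.1]{K1} all hold, and in particular $R_s(\fp_{P_\varphi})$ is Noetherian. On the other hand, $Y_{P_\varphi}=Y_{P_n}$ has a non-polyhedral cone of curves. Hence condition (6) of that theorem, the finite generation of the Cox ring, fails in every characteristic.
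\end{Remark}

\begin{Example}
The inner normals of $P_2$ are $(3,2)$, $(-3,2)$, $(5,-2)$ and $(-1,-2)$. Adding the ray $(0,1)$ gives a fan whose class group is torsion-free. By \cite[Remark~2.7]{K1}, the Cox ring of the blow-up at $(1,1)$ is the extended symbolic Rees ring of the height two toric prime
\[
I=\bigl(x_1^3x_3^5-x_2^3x_4,\ x_1^2x_2^2x_5-x_3^2x_4^2\bigr):(x_1\cdots x_5)^\infty\subset k[x_1,\dots,x_5].
\]
This ring contains the extended symbolic Rees ring of $\fp_{P_2}$ as a pure subring. So the symbolic Rees ring of $I$ is not Noetherian over any field.
\end{Example}

\begin{Remark}
Proposition~\ref{nef} is false for odd $n\ge3$. The polygon $Q$ with vertices
\[
(0,0),\quad\Bigl(n-1,\,-\frac{3(n-1)}2\Bigr),\quad\Bigl(n,\,-\frac{n-1}2\Bigr),\quad(1,0)
\]
contains $\binom{n+1}2+1$ lattice points, so $H_Q-nE$ is effective. One computes
\[
(H_Q-nE).N(t)=\frac{(n^2-1)t-n/2}{n+1},
\]
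and this is negative at $t=t_-$.
\end{Remark}

\begin{Remark}\label{triangles}
The classes $N_\pm$ are orthogonal to the curve $V$, which meets the torus. For this reason the Seshadri constant of $H_{P_n}$ at $(1,1)$ is rational. It equals the width $4(n+1)$, since $N(\frac12)$ is nef and orthogonal to $V$.

For a triangle $P$, the product of the Seshadri constant and $\tau(P)$ is $2|P|$. An irrational value of $\widehat\alpha(\fp_{a,b,c})$ would therefore require a nef class of square zero that is positive on every curve meeting the torus. Our construction does not give such a class, and the two problems of~\cite{K1} on $\fp_{a,b,c}$ remain open.
\end{Remark}

\end{document}
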